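# Hofer-generic mixing and the Lagrangian Hofer metric on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hamiltonian orbit of every embedded circle in every compact symplectic surface has infinite Hofer diameter. This includes arbitrarily small circles, between which the filtered Fukaya category of the surface measures only bounded distances. The result follows from a dynamical theorem. Fix $\varepsilon>0$ and consider the circles that do not cut off a planar piece of area less than $\varepsilon$. For a Hofer-open and dense set of Hamiltonian diffeomorphisms $\psi$, and any two such circles $K,K'$, the energy needed to disjoin $\psi^n(K)$ from $K'$ grows linearly in $n$. The main tools are filtered Floer theory on symmetric products and counting quasimorphisms on surface braid groups.

## Introduction

### Background

Let $(\Sigma,\omega)$ be a compact connected surface of area $1$, possibly with boundary. Let $\mathrm{Ham}(\Sigma)$ be the group generated by Hamiltonians supported in its interior. Hofer's norm $\|\varphi\|$ is the infimum of $\int_0^1\operatorname{osc}H_t\,dt$ over all Hamiltonians generating $\varphi$, and $d(\varphi,\psi)=\|\varphi^{-1}\psi\|$ is a bi-invariant metric.

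By a *circle* we mean a smoothly embedded circle in the interior of $\Sigma$. The Hamiltonian orbit $\mathcal L(K)$ of a circle $K$ carries the Lagrangian Hofer metric
$$d(K_0,K_1)=\inf\{\|\chi\|:\chi(K_0)=K_1\}.$$
A basic question is whether $\mathcal L(K)$ has infinite diameter. For the equator of the sphere this is Problem 32 in [MS17], recently solved by Polterovich and Shelukhin [PS26].

Filtered Floer theory is the standard source of lower bounds for this metric. The filtered Fukaya category of Ambrosioni [Amb23] organizes such bounds into an interleaving distance on Lagrangians [BCZ23, ABC26]. For small circles this distance says little. Suppose $\Sigma$ is closed of positive genus and $K$ bounds a disc of area $A$. Then $K$ is an object of the category, and $T^A$ times its unit is a boundary. So the interleaving distances between Hamiltonian images of $K$ are bounded by a multiple of $A$. In the plane the Hofer diameter of a circle is itself finite [Ush13]. One might therefore expect small circles to have finite diameter in every surface. We show that this never happens in a compact one.

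### Main results

**Theorem A.** *For every circle $K$ in every compact connected surface, $\mathcal L(K)$ has infinite Hofer diameter.*

We deduce this from a statement about typical Hamiltonian dynamics. The *disjunction energy* of two circles is
$$e(K,K')=\inf\{\|\chi\|:\chi(K)\cap K'=\emptyset\}\in[0,\infty].$$
Fix $0<\varepsilon<\frac12$. Call a circle *$\varepsilon$-large* unless it separates $\Sigma$ and one of its sides has genus zero and area less than $\varepsilon$. Every circle is $\varepsilon$-large for small $\varepsilon$. Put
$$v_\varepsilon(\psi)=\inf_{K,K'\ \varepsilon\text{-large}}\ \liminf_{n\to\infty}\frac{e(\psi^n(K),K')}{n},\qquad \mathcal M_\varepsilon=\{\psi\in\mathrm{Ham}(\Sigma):v_\varepsilon(\psi)>0\}.$$

**Theorem B.** *The set $\mathcal M_\varepsilon$ is open and dense in Hofer's metric. It contains balls of arbitrarily large radius.*

**Corollary C.** *Every $\psi\in\mathcal M_\varepsilon$ has the following properties.*

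1. *If $U,V\subset\Sigma$ are connected open sets of area greater than $\varepsilon$, then $\psi^n(U)\cap V\neq\emptyset$ for all sufficiently large $|n|$.*
2. *No non-trivial power of $\psi$ preserves an $\varepsilon$-large circle.*

Thus topological mixing at any fixed scale holds on a Hofer-open and dense set. By KAM theory, invariant circles can persist under all $C^\infty$-small perturbations. Corollary C says that all large invariant circles can be destroyed at once by an arbitrarily Hofer-small perturbation, and that further small perturbations cannot bring them back. The scale $\varepsilon$ cannot be dropped, because the maps that fix some open set pointwise are Hofer-dense (see Section 4.2).

The proof has three steps. We fill $\Sigma$ almost completely with $m$ small discs and complete their boundaries to a monotone link. In the Floer theory of this link, a holomorphic strip pays a fixed amount of action each time it meets the diagonal of the symmetric product. It follows that two maps at Hofer distance $\rho$ have orbits whose braids differ by $O(\rho)$ half twists.

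Next, we perturb any given map so that it preserves the discs and braids them in a pseudo-Anosov way that cannot be run backwards. In positive genus the link has $2g$ further components, and we have no control over the corresponding strands. We choose the braid so that its properties survive the deletion of any $2g$ strands.

Finally, a counting quasimorphism adapted to the given orbit shows that its braid is linearly many half twists away from the braids of any map that disjoins two large circles.

### Relation to previous work

Khanevsky proved that the space of diameters of the disc is unbounded [Kha09]. Non-contractible circles were studied by Usher [Ush13] and Zapolsky [Zap13], and links in the disc by Trifa [Tri24]. Serraille and Trifa [ST25] reduced the equator problem to the non-vanishing of a combination of link quasimorphisms. The equator case of Theorem A is the theorem of Polterovich and Shelukhin [PS26], which we do not use. To our knowledge Theorem A is new for all other contractible circles in closed surfaces, and Theorem B is new for every surface.

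The Floer theory we use is due to Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith [CGHMSS22]. Morabito [Mor23] used its dependence on the diagonal to bound Hofer norms by linking numbers. Alves and Meiwes [AM24] proved that braids of periodic orbits are stable under Hofer-small perturbations. Proposition 2.1 is an estimate in this line. Such an estimate is also a natural route to the equator theorem, and we claim no priority for it over [PS26].

The counting quasimorphisms are those of Fujiwara [Fuj98], Bestvina–Fujiwara [BF02] and Calegari–Fujiwara [CF10]. Curve graphs were brought into the study of diffeomorphism groups by Bowden, Hensel and Webb [BHW22]. Our graph is a finite analogue of the graphs of balanced curves of Jia and Webb [JW25], who constructed quasimorphisms vanishing on stabilizers of equators and left open whether they are Hofer-Lipschitz.

Corollary C can be compared with generic ergodicity in the $C^0$ topology [OU41] and generic transitivity in the $C^1$ topology [BC04].

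### Future work

Our argument uses that the diagonal of a symmetric product of a surface has codimension two. We prove nothing in higher dimensions, where it is natural to ask whether every closed Lagrangian in a closed symplectic manifold has an orbit of infinite diameter.

### Organization of the paper

Section 1 introduces the links, their Floer complexes and a hyperbolic graph. Section 2 bounds the number of half twists by the Hofer distance. Section 3 constructs the braid and the quasimorphisms. Section 4 proves the results stated above.

## 1. Preliminaries

### 1.1. Conventions

If $\Sigma$ has boundary, we cap it off by discs of small total area $\delta>0$ and call the resulting closed surface $S$. Otherwise $S=\Sigma$ and $\delta=0$. Extension by the identity maps $\mathrm{Ham}(\Sigma)$ to $\mathrm{Ham}(S)$ without increasing norms. Let $g$ be the genus of $S$, and set
$$s=2g,\qquad r=2s+2.$$

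We use the following standard consequences of Moser's theorem, for discs in the interior of $\Sigma$.

* A connected open set of area greater than $j\lambda$ contains $j$ disjoint closed discs of area $\lambda$. The group $\mathrm{Ham}(\Sigma)$ acts transitively on such families of discs.
* A disc of area $A$ supports a Hamiltonian diffeomorphism of norm at most $A$ which is a right Dehn twist in a thin collar of the boundary and the identity elsewhere. It is obtained by rotating the inside through a full turn.
* Two disjoint discs of equal area inside a disc of area $A$ are exchanged by a half twist of the larger disc with norm at most $A$.

### 1.2. Links

Fix an integer $m\ge 20g+10$ and a small $\eta>0$, and put
$$\lambda=\frac{1+\delta+2\eta(m+3g-1)}{m+g+1}.$$
In the interior of $\Sigma$ choose disjoint closed discs $D_1,\dots,D_m$ of area $\lambda$. Choose also $g$ closed annuli of area $\lambda-2\eta$, disjoint from each other and from the discs, whose complement in $S$ is connected and planar.

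The remaining region of $S$ has $m+2g$ boundary circles and area $\lambda-2\eta(m+2g-1)$. We take $\eta$ and $\delta$ so small that this area exceeds $\delta$. Then the discs and annuli do fit into $\Sigma$, and $\lambda<1/m$.

Let $L$ be the union of the boundaries of the discs and annuli. It has $k=m+s$ components. Each component of $S\setminus L$ has planar closure, and if it has area $A$ and $j$ boundary circles, then $A+2\eta(j-1)=\lambda$. So $L$ is an $\eta$-monotone link in the sense of [CGHMSS22, Definition 1.12].

We also fix a closed disc $W$ in the interior of $\Sigma$, of area less than $(r+1)\lambda$. It contains $D_1,\dots,D_r$ in its interior and is disjoint from the other discs and from the annuli.

### 1.3. The Floer complex of a link

Let $M=\mathrm{Sym}^k(S)$, let $\Delta\subset M$ be the diagonal divisor, and let $\mathbb L\subset M\setminus\Delta$ be the torus of configurations with one point on each component of $L$. A *chord* of $\varphi\in\mathrm{Ham}(S)$ is a point $x\in\mathbb L$ with $\varphi(x)\in\mathbb L$. If $H$ generates $\varphi$, we also regard $x$ as the path $t\mapsto\varphi_H^t(x)$ in $M\setminus\Delta$.

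Suppose that $\varphi(L)$ is transverse to $L$. Choose a neighbourhood $V$ of $\Delta$ whose closure misses all the tori $\varphi_H^t(\mathbb L)$. There is a Kähler form $\omega_V$ on $M$ which agrees outside $V$ with the form induced by $\omega$. Let $\kappa:M\to[0,1]$ be smooth, equal to $0$ near $\Delta$ and to $1$ outside $V$, and set
$$F_t(\{x_1,\dots,x_k\})=\kappa\cdot\sum_i H_t(x_i).$$
The Hamiltonian chords of $F$ from $\mathbb L$ to $\mathbb L$ are the chords of $\varphi$. A chord $x$ with a capping $\hat x$ has action
$$\mathcal A_F(x,\hat x)=\int_0^1F_t(x(t))\,dt-\int\hat x^*\omega_V-\eta\,\hat x\cdot\Delta.$$
We use generic tame almost complex structures which are standard near $\Delta$. The following is the Floer-theoretic input. Homological conventions are as in [ST25, Section 3.1].

**Theorem 1.1** ([CGHMSS22, Sections 4–6]). *The Floer complex $CF(F)$ is well defined. It is a finite-dimensional vector space over $\mathbb C((T))$, generated by the capped contractible chords and filtered by $\mathcal A_F$, with $T$ lowering the action by $\lambda$. Its homology is non-zero. The continuation maps between two such complexes induce mutually inverse isomorphisms on homology.*

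Compactness works as in monotone Floer theory, because $\omega_V(u)+\eta\,u\cdot\Delta=\frac\lambda2\mu(u)$ for discs $u$ with boundary on $\mathbb L$, where $\mu$ is the Maslov index.

### 1.4. Mapping classes and a hyperbolic graph

Fix $P\in\mathbb L$ and regard it as a set of $k$ marked points. Let $P_0\subset P$ be the $m$ points that lie on the circles $\partial D_i$. Let $G\subset\mathrm{Mod}(S,P)$ be the group of mapping classes that become trivial when $P$ is forgotten. It contains the *half twists*, which exchange two marked points inside a twice-marked disc.

Fix thin disjoint neighbourhoods of the components of $L$, away from $\partial W$. For $x\in\mathbb L$, let $\theta_x$ be the end of an isotopy which is supported in these neighbourhoods, preserves $L$, and moves $P$ to $x$. The possible choices of $\theta_P$ form a subgroup $\Pi\subset G$. A chord $x$ of $\varphi$ defines the class
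$$[\varphi,x]=\big[\theta_{\varphi(x)}^{-1}\circ\varphi\circ\theta_x\big]\in G.$$
It is well defined up to multiplication by $\Pi$ on either side, and any representative may be used below.

Let $\mathcal X$ be the following graph. Its vertices are the isotopy classes of simple closed curves in $S\setminus P$ that do not bound a disc with fewer than $r$ marked points. Two vertices are adjacent if their intersection number is at most $R$. There are finitely many orbits of vertices and $\mathrm{Mod}(S,P)$ is finitely generated, so we can fix $R$ such that $\mathcal X$ is connected. We denote by $o$ the vertex $\partial W$, and by $d_{\mathcal X}$ the graph metric.

For $T\subset P$, let $\mathcal C(T)$ be the curve graph of $(S,T)$.

**Lemma 1.2.**

1. *The graph $\mathcal X$ is Gromov hyperbolic. The distance between two vertices is bounded in terms of their intersection number.*
2. *If $|P\setminus T|\le2s$, forgetting marked points defines a Lipschitz map $\pi_T:\mathcal X\to\mathcal C(T)$.*
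3. *Every half twist and every element of $\Pi$ fixes a vertex.*

*Proof.* A *witness* is an essential connected subsurface that every vertex meets essentially. Vokes [Vok22, Corollary 1.5] proves hyperbolicity for any connected graph of multicurves with the following properties: it is invariant under the mapping class group, adjacent vertices have bounded intersection number, no witness is an annulus, and no two witnesses are disjoint.

A subsurface inside a disc with fewer than $r$ marked points is not a witness, since some vertex lies outside that disc. A boundary curve of a witness is not a vertex, so it bounds such a disc, which must lie on the side away from the witness. This rules out annular witnesses and pairs of disjoint witnesses. The second assertion of (1) holds because there are finitely many orbits of pairs of curves with a given intersection number.

For (2), a vertex remains essential in $(S,T)$ because $r-2s=2$. Intersection numbers do not increase under forgetting, and they bound distances in $\mathcal C(T)$.

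For (3), the group $\Pi$ fixes $o$, and every twice-marked disc is disjoint from some vertex. ∎

The *defect* of a quasimorphism $q$ is the supremum of $|q(fh)-q(f)-q(h)|$. We call a homogeneous quasimorphism $q:G\to\mathbb R$ *dominated* if
$$|q(h)|\le d_{\mathcal X}(v,hv)\quad\text{for all }h\in G\text{ and all vertices }v.$$
By Lemma 1.2(3), a dominated quasimorphism vanishes on half twists and on $\Pi$.

We will use three facts about pseudo-Anosov classes $f,f'$ of $(S,T)$.

**(P1)** Pseudo-Anosov classes are exactly the classes that act loxodromically on the hyperbolic graph $\mathcal C(T)$ [MM99].

**(P2)** A class that fixes one of the two fixed points of $f$ at infinity is pseudo-Anosov or has finite order [BF02, Propositions 6 and 11].

**(P3)** Let $G'\subset\mathrm{Mod}(S,T)$ contain $f$ and $f'$ and not be virtually cyclic, and let $v,v'$ be vertices. Suppose there are $h_\nu\in G'$ and integers $a_\nu\to\infty$, $b_\nu\ge0$ such that the distances from $h_\nu v$ to $v'$ and from $h_\nu f^{a_\nu}v$ to $f'^{\,b_\nu}v'$ stay bounded. Then some positive powers of $f$ and $f'$ are conjugate in $G'$ [BF02, Propositions 6 and 11].

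## 2. Hofer distance and half twists

**Proposition 2.1.** *Let $\varphi,\psi\in\mathrm{Ham}(S)$ satisfy $d(\varphi,\psi)<\rho$. Then there are a chord $x$ of $\varphi$ and a chord $y$ of $\psi$ such that*
$$[\psi,y]=p\,[\varphi,x]\,p'\,\sigma_1\cdots\sigma_N,\qquad N\le k\rho/\eta,$$
*where $p,p'\in\Pi$ and each $\sigma_i$ is a half twist or the inverse of one. In particular, every dominated quasimorphism $q$ of defect at most $C$ satisfies*
$$\big|q([\varphi,x])-q([\psi,y])\big|\le(k\rho/\eta+2)\,C.$$

*Proof.* Choose $H^0$ and $H^1$ generating $\varphi$ and $\psi$ with $\int\operatorname{osc}(H^1_t-H^0_t)\,dt<\rho$. After adding a function of time to $H^1$, we may assume that $H^1_t-H^0_t$ vanishes somewhere for each $t$.

Suppose first that $\varphi(L)$ and $\psi(L)$ are transverse to $L$. Define $F^0$ and $F^1$ as in Section 1.3, using the same $V$ and $\kappa$. Then
$$E:=\int_0^1\operatorname{osc}(F^1_t-F^0_t)\,dt<k\rho.$$
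Let $\Phi:CF(F^0)\to CF(F^1)$ and $\Psi:CF(F^1)\to CF(F^0)$ be the continuation maps of the linear homotopies.

The Hamiltonians in these homotopies vanish near $\Delta$, and the almost complex structures are standard there. So every continuation strip $u$ is holomorphic near $\Delta$. It meets $\Delta$ in finitely many points, each with positive multiplicity. If $u$ contributes to $\Phi$ and runs from a capped chord $x$ to a capped chord $y$, the energy identity gives
$$\mathcal A_{F^0}(x)-\mathcal A_{F^1}(y)\ \ge\ \eta\,u\cdot\Delta-\int_0^1\max(F^1_t-F^0_t)\,dt.\tag{2.1}$$
The same inequality holds for $\Psi$ with the roles of $F^0$ and $F^1$ exchanged.

Take a non-zero class in $HF(F^0)$, and let $c$ be the infimum of the action levels of the cycles representing it. This number is finite. Choose a representative $z$ all of whose terms have action less than $c+k\rho-E$. The cycle $\Psi\Phi(z)$ represents the same class, so it has a term $x'$ of action at least $c$. Hence there are a term $x$ of $z$, a generator $y$ of $CF(F^1)$, and continuation strips $u$ from $x$ to $y$ and $u'$ from $y$ to $x'$. Adding the two instances of (2.1) gives
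$$k\rho-E\ >\ \mathcal A_{F^0}(x)-\mathcal A_{F^0}(x')\ \ge\ \eta\,(u\cdot\Delta+u'\cdot\Delta)-E.$$
Therefore $N:=u\cdot\Delta\le k\rho/\eta$.

Compactify $u$ to a square. Two opposite sides are the paths $x$ and $y$, and the other two lie in $\mathbb L$. Perturb $u$ by a small generic translation in local holomorphic coordinates near each point of $u^{-1}(\Delta)$. It then meets $\Delta$ transversely in exactly $N$ smooth points. So its boundary is a product of $N$ conjugates of meridians of $\Delta$ in the braid group $\pi_1(M\setminus\Delta)$.

Extending loops of configurations to isotopies of $S$ maps this braid group to $G$. A meridian of $\Delta$ goes to a half twist, and a loop in $\mathbb L$ goes to an element of $\Pi$. The paths $x$ and $y$, closed up in $\mathbb L$, go to $[\varphi,x]$ and $[\psi,y]$. Since conjugates of half twists are half twists, this gives the required factorization.

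In general, approximate $H^0$ and $H^1$ in $C^\infty$ by Hamiltonians satisfying the transversality condition. By compactness of $\mathbb L$, a subsequence of the resulting chords converges to chords $x$ of $\varphi$ and $y$ of $\psi$. The maps $\theta$ can be chosen to converge too. The mapping classes are then eventually equal to $[\varphi,x]$ and $[\psi,y]$. ∎

The chords in Proposition 2.1 do not depend on $q$. We may therefore choose $q$ after the chords are known.

## 3. Irreversible braids

### 3.1. Counting quasimorphisms

The next lemma adapts the construction of [Fuj98, CF10] to count a family of patterns at once.

Let $J$ be an oriented geodesic in $\mathcal X$. We say that $J$ is *$(\ell,C)$-reversible* if there are $h\in G$ and subsegments $[a,b]$ and $[a',b']$ of $J$, both oriented like $J$, such that
$$d_{\mathcal X}(a,b)=\ell,\qquad d_{\mathcal X}(ha,b')\le C,\qquad d_{\mathcal X}(hb,a')\le C.$$

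**Lemma 3.1.** *There is $C_0\ge2$, depending only on the hyperbolicity constant of $\mathcal X$, with the following property. Let $f\in G$, let $J$ be a geodesic from $o$ to $fo$, and let $\ell\ge C_0$ be an integer. If $J$ is not $(\ell,C_0)$-reversible, there is a dominated quasimorphism $q$ of defect at most $C_0$ with*
$$q(f)\ge d_{\mathcal X}(o,fo)/\ell-C_0.$$

*Proof.* A *pattern* is a $G$-translate of an oriented subsegment of $J$ of length $\ell$. For an edge path $p$, let $N(p)$ be the maximal number of non-overlapping subpaths of $p$ that are patterns. Then $N(p)\le|p|/2$. Define
$$c(v,w)=\max_p\big(d_{\mathcal X}(v,w)-|p|+N(p)\big),$$
where $p$ runs over the edge paths from $v$ to $w$. This function is $G$-invariant and 2-Lipschitz in each variable, and $0\le c\le d_{\mathcal X}$.

Replacing a subpath $p'$ of a maximizer by a geodesic destroys at most $|p'|/2+2$ patterns. Hence $|p'|\le2d'+4$, where $d'$ is the distance between the ends of $p'$. So maximizers are uniform quasi-geodesics. By the Morse lemma they lie within Hausdorff distance $C_1$ of geodesics, where $C_1$ depends only on the hyperbolicity constant.

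Let $w$ lie on a geodesic from $v$ to $v'$. Concatenation gives $c(v,v')\ge c(v,w)+c(w,v')$. Conversely, cut a maximizer for $(v,v')$ at a vertex within $C_1$ of $w$. This destroys at most one pattern, so
$$c(v,v')\le c(v,w)+c(w,v')+4C_1+1.$$
Apply these inequalities near the centre of a geodesic triangle. They show that $q_0(h)=c(o,ho)-c(ho,o)$ is a quasimorphism whose defect is bounded in terms of the hyperbolicity constant. Its homogenization $q$ has uniformly bounded defect and is uniformly close to $q_0$. It is dominated, since
$$|q(h)|\le\lim_{n\to\infty} d_{\mathcal X}(o,h^no)/n\le d_{\mathcal X}(v,hv)\quad\text{for every vertex }v.$$

The path $J$ shows that $c(o,fo)\ge\lfloor d_{\mathcal X}(o,fo)/\ell\rfloor$. Suppose that $c(fo,o)>0$. Then a maximizer from $fo$ to $o$ contains a pattern $h[a,b]$. The points $ha$ and $hb$ lie within $C_1$ of vertices $b'$ and $a'$ of $J$. A uniform quasi-geodesic backtracks along $J$ only by a bounded amount, so $a'$ precedes $b'$ if $C_0$, and hence $\ell$, is large. This makes $J$ reversible, contrary to the assumption. Thus $c(fo,o)=0$, and the estimate follows. ∎

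### 3.2. A braid of small Hofer norm

A diffeomorphism that preserves each $D_i$ determines a class in the pure mapping class group $\mathrm{PMod}(S,P_0)$, by collapsing each disc to a point. For such a class $\beta$ and $T\subset P_0$, let $\beta_T$ be its image in $\mathrm{PMod}(S,T)$. Call $T\subset P_0$ *admissible* if it omits at most $s$ points of $P_0$.

**Lemma 3.2.** *There is $\chi\in\mathrm{Ham}(\Sigma)$ which preserves each $D_i$ and satisfies $\|\chi\|\le C_g\lambda$, where $C_g$ depends only on $g$. Its class $\beta$ has the following properties for all admissible $T$ and $T'$.*

*(a) The class $\beta_T$ is pseudo-Anosov.*

*(b) No homeomorphism $(S,T)\to(S,T')$ that is isotopic to the identity of $S$ conjugates a negative power of $\beta_T$ to a positive power of $\beta_{T'}$.*

*Proof.* Write $\tau_\gamma$ for the right Dehn twist about a curve $\gamma$. We take $\beta=\tau_\gamma\, b$, and first define $b$.

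If $g=0$, put $b=\tau_o$.

If $g\ge1$, fix a primitive class $\alpha\in H^1(S;\mathbb Z)$. Given a pure class and an isotopy from the identity to it, each marked point traces a loop. We call the value of $\alpha$ on this loop the *winding* of the point. Windings are independent of the isotopy if $g\ge2$. If $g=1$ they are defined up to a common additive constant, which we will fix by requiring that most of them vanish.

Join two of the discs outside $W$ by two arcs whose union has $\alpha$-value $1$, avoiding $W$, the caps and the other discs. The half twist along one arc, followed by the inverse half twist along the other, gives these discs windings $+1$ and $-1$. Two such moves give a triple of discs the windings $(2,-1,-1)$. Let $b$ be the product of these moves over $s+1$ disjoint triples.

In both cases $b$ fixes $o$, and $b_T$ has infinite order for every admissible $T$.

*Property (a).* The group $\mathrm{PMod}(S,P_0)$ is finitely generated and surjects onto each $\mathrm{PMod}(S,T)$. By Maher's theorem [Mah11], a simple random walk on it is pseudo-Anosov in each of these quotients with probability tending to one. There are finitely many $T$, so there is a class $\xi$ with $\xi_T$ pseudo-Anosov for every admissible $T$. Put $\gamma=\xi^n(o)$, so that
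$$\beta=\xi^n\tau_o\xi^{-n}b.$$
Fix $T$ and work in $\mathcal C(T)$. By (P2), neither $\tau_o$ nor $b$ fixes a fixed point of $\xi$ at infinity. Hence the Gromov products $(\xi^{-n}o\mid\tau_o\xi^{-n}o)_o$ and $(\xi^no\mid b\,\xi^no)_o$ are bounded independently of $n$.

Consider the $\beta$-invariant broken geodesic through
$$\dots,\ o,\ \xi^no,\ \beta o,\ \beta\xi^no,\ \beta^2o,\ \dots$$
Its segments have lengths tending to infinity with $n$, and the Gromov products at its corners are the bounded quantities above. For large $n$ it is therefore a quasi-geodesic, and $\beta_T$ is pseudo-Anosov by (P1). Fix $n$ so that this holds for all admissible $T$.

*Property (b) for $g\ge1$.* The twist $\tau_\gamma$ is supported in a disc, so $\beta$ has the same windings as $b$. Conjugation by a map isotopic to the identity permutes the windings. A positive power of $\beta_{T'}$ has at most $s+1$ points of positive winding. A negative power of $\beta_T$ has at least $2(s+1)-s=s+2$ such points. So the two are not conjugate.

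*Property (b) for $g=0$.* Here $T=T'=P_0$. Let $w$ be the class of $\tau_o$ in $H_1(\mathrm{PMod}(S,P_0);\mathbb Q)$. The class of $\beta$ is $2w$. A conjugacy as in (b) would make the class of some right Dehn twist a negative multiple of $w$.

Forget all marked points except two on each side of $o$. The first homology of the resulting pure mapping class group is $\mathbb Q^2$. In it, the class of a right Dehn twist is either $0$ or one of three pairwise linearly independent vectors, and the image of $w$ is one of these three. So no right twist has class a negative multiple of $w$.

*Realization.* The curve $\gamma$ bounds a disc with $r$ marked points. We may represent it by the boundary of a thin neighbourhood of $D_1,\dots,D_r$ and $r-1$ connecting arcs that avoid the caps. This neighbourhood has area less than $(r+1)\lambda$. Similarly, each of the $4(s+1)$ half twists in $b$ can be supported in a disc of area less than $3\lambda$ that meets no third disc $D_i$. By Section 1.1, all these factors are realized in $\mathrm{Ham}(\Sigma)$, and their product has norm at most $C_g\lambda$. ∎

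### 3.3. Chords of iterates

**Proposition 3.3.** *Suppose that $\psi\in\mathrm{Ham}(\Sigma)$ preserves each $D_i$ and has the class $\beta$ of Lemma 3.2. Then there is $c>0$ with the following property. For every $n\ge1$ and every chord $x$ of $\psi^n$, there is a dominated quasimorphism $q$ of defect at most $C_0$ such that*
$$|q([\psi^n,x])|\ge cn-C_0.$$

We do not assume that $\psi$ preserves the annuli. Thus $s$ of the points of $\psi^i(x)$ may lie anywhere outside the discs. All constants in the proof are independent of $n$ and $x$.

*Proof.* *Step 1: a quasi-geodesic.* In a collar of $\partial W$ disjoint from $L$, choose two families, each consisting of $s+1$ disjoint parallel copies of $\partial W$. Choose them so that the curves of the second family are transverse to the images of the curves of the first family under $\psi$ and $\psi^{-1}$.

For $0\le i\le n$, let $c_i$ be a curve that misses the configuration $\psi^i(x)$, taken from the first family if $i$ is even and from the second if $i$ is odd. Such a curve exists because at most $s$ points of $\psi^i(x)$ lie in the collar. Put
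$$\gamma_i=\theta_x^{-1}\psi^{-i}(c_i).$$
Every disc bounded by $\gamma_i$ contains at least $r$ points of $P_0$, so $\gamma_i$ is a vertex of $\mathcal X$. We have
$$\gamma_0=o,\qquad\gamma_n=[\psi^n,x]^{-1}o,\qquad\pi_T(\gamma_i)=\beta_T^{-i}o\quad\text{for admissible }T.\tag{3.1}$$

The intersection number of $\gamma_i$ and $\gamma_{i+1}$ is at most $\#(\psi(c_i)\cap c_{i+1})$, which is bounded. So $d_{\mathcal X}(\gamma_i,\gamma_{i+1})$ is bounded, by Lemma 1.2(1). On the other hand, $\pi_{P_0}$ is Lipschitz and $\beta$ is loxodromic on $\mathcal C(P_0)$. Hence
$$d_{\mathcal X}(\gamma_i,\gamma_j)\ge c_*|i-j|$$
for some $c_*>0$. Thus $(\gamma_i)$ is a uniform quasi-geodesic. It stays within bounded Hausdorff distance of any geodesic $J$ from $\gamma_0$ to $\gamma_n$.

*Step 2: irreversibility.* We claim that there is $\ell\ge C_0$ such that no such $J$, for any $n$ and $x$, is $(\ell,C_0)$-reversible.

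Suppose not. By Step 1 we obtain a sequence of chords, elements $h\in G$, and indices $i<j$ and $i'<j'$ with $j-i\to\infty$, such that
$$d_{\mathcal X}(h\gamma_i,\gamma_{j'})\quad\text{and}\quad d_{\mathcal X}(h\gamma_j,\gamma_{i'})$$
stay bounded. Put $T=P_0\cap h^{-1}(P_0)$ and $T'=h(T)$. Both sets are admissible, because $P\setminus P_0$ has $s$ points. After passing to a subsequence, they are independent of the term of the sequence.

The class $h$ induces a map $\bar h:(S,T)\to(S,T')$ with $\pi_{T'}\circ h=\bar h\circ\pi_T$. Set $\tilde h=\beta_{T'}^{\,j'}\,\bar h\,\beta_T^{-i}$. This map is isotopic to the identity of $S$. Apply the Lipschitz map $\pi_{T'}$ and use (3.1). In $\mathcal C(T')$, we find that

* $\tilde h(o)$ stays at bounded distance from $o$;
* $\tilde h\,\beta_T^{-(j-i)}(o)$ stays at bounded distance from $\beta_{T'}^{\,j'-i'}(o)$.

Identify $(S,T)$ with $(S,T')$ by a fixed homeomorphism isotopic to the identity. Apply (P3) to the kernel of $\mathrm{Mod}(S,T')\to\mathrm{Mod}(S)$, with $f=\beta_T^{-1}$ and $f'=\beta_{T'}$. These classes are pseudo-Anosov by Lemma 3.2(a). The conclusion of (P3) contradicts Lemma 3.2(b), which proves the claim.

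*Step 3: the quasimorphism.* Apply Lemma 3.1 to $f=[\psi^n,x]^{-1}$. Since $d_{\mathcal X}(o,fo)\ge c_*n$, the proposition follows with $c=c_*/\ell$. ∎

## 4. Proofs of the main results

### 4.1. Linear growth of the disjunction energy

The following is a more precise form of the main estimate.

**Theorem 4.1.** *Suppose that $r\lambda<\varepsilon$, and let $\psi$ and $c$ be as in Proposition 3.3. For any $\varepsilon$-large circles $K$ and $K'$ there is a constant $C$ such that*
$$e(\psi^n(K),K')\ \ge\ \frac{\eta\,c}{k\,C_0}\,n-C\qquad\text{for all }n\ge1.$$
*In particular, $\psi\in\mathcal M_\varepsilon$.*

*Proof.* Every disc in $S$ bounded by $K$ meets $\Sigma$ in a connected set of area at least $\varepsilon>r\lambda$. By Section 1.1 there is $\zeta\in\mathrm{Ham}(\Sigma)$ such that every disc bounded by $K_0=\zeta^{-1}(K)$ contains $r$ of the $D_i$ in its interior. If $K$ is not contractible in $S$, this condition is empty. Choose $\zeta'$ and $K_0'=\zeta'^{-1}(K')$ in the same way. We may assume that $K_0$ and $K_0'$ are transverse to $\partial W$.

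Suppose that $\chi\psi^n(K)\cap K'=\emptyset$, and put $\psi'=\zeta'^{-1}\chi\,\psi^n\zeta$. Then $\psi'(K_0)\cap K_0'=\emptyset$. By bi-invariance,
$$d(\psi^n,\psi')<\rho:=\|\chi\|+\|\zeta\|+\|\zeta'\|+1.$$

Let $y$ be any chord of $\psi'$. Perturb $K_0$ slightly so that it misses $y$, and perturb $K_0'$ so that it misses $\psi'(y)$. The perturbations can be taken small enough to preserve all the properties above and the numbers of intersections with $\partial W$. Then
$$v=\theta_y^{-1}(K_0),\qquad v'=\theta_{\psi'(y)}^{-1}(K_0')$$
are vertices of $\mathcal X$.

The maps $\theta$ are the identity near $\partial W$. So the intersection numbers of $v$ and $v'$ with $o$ are at most $\#(K_0\cap\partial W)$ and $\#(K_0'\cap\partial W)$. Moreover, $[\psi',y]\,v$ is disjoint from $v'$. By Lemma 1.2(1),
$$d_{\mathcal X}\big(o,[\psi',y]\,o\big)\le C_2,$$
where $C_2$ does not depend on $n$, $\chi$ or $y$. Therefore $|q([\psi',y])|\le C_2$ for every dominated $q$.

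Now take the chords $x$ of $\psi^n$ and $y$ of $\psi'$ given by Proposition 2.1. Then take the quasimorphism $q$ that Proposition 3.3 assigns to $x$. We obtain
$$cn-C_0\ \le\ |q([\psi^n,x])|\ \le\ C_2+(k\rho/\eta+2)\,C_0.$$
Solving for $\|\chi\|$ and taking the infimum over $\chi$ proves the theorem. ∎

### 4.2. Proof of Theorem B

*Openness and large balls.* By bi-invariance, $d(\varphi^n,\psi^n)\le n\,d(\varphi,\psi)$. Hence
$$e(\varphi^n(K),K')\ge e(\psi^n(K),K')-n\,d(\varphi,\psi),$$
and so $v_\varepsilon(\varphi)\ge v_\varepsilon(\psi)-d(\varphi,\psi)$. Thus $\mathcal M_\varepsilon$ contains the open ball of radius $v_\varepsilon(\psi)$ about each of its points $\psi$. Since $v_\varepsilon(\psi^j)\ge j\,v_\varepsilon(\psi)$ for $j\ge1$, it contains arbitrarily large balls as soon as it is non-empty.

*Density.* Let $\varphi$ be generated by $H$, and let $a>0$. Choose a triangulation of $\Sigma$ so fine that every $H_t$ varies by less than $a$ on a fixed neighbourhood of each triangle. Arrange that its 1-skeleton contains $g$ disjoint interior circles whose complement is connected and planar.

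Take $m$ large, and then $\eta$ and $\delta$ small as in Section 1.2. Thicken the $g$ circles to annuli of area $\lambda-2\eta$. What remains of $\Sigma$ is connected and has area slightly greater than $m\lambda$.

By moving the other edges we can transfer area between adjacent triangles. We can thus arrange that the part of each triangle outside the annuli has area slightly greater than an integer multiple of $\lambda$, and that these integers add up to $m$. The amounts transferred tend to zero as $m\to\infty$, so the triangles stay inside the chosen neighbourhoods. Placing the discs $D_i$ in these pieces gives a link as in Section 1.2, such that each $H_t$ varies by less than $a$ near each $D_i$.

Choose points $p_i\in D_i$, and cut-off functions $f_i$ with values in $[0,1]$ and disjoint supports, equal to $1$ near $D_i$ and supported close to $D_i$. Put
$$H'_t=H_t-\sum_i f_i\cdot\big(H_t-H_t(p_i)\big).$$
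Then $|H'-H|\le a$, so the time-one map $\varphi'$ of $H'$ satisfies $d(\varphi,\varphi')\le2a$. The flow of $H'$ fixes a neighbourhood of each $D_i$ pointwise at all times. Hence the class of $\varphi'$ in $\mathrm{PMod}(S,P_0)$ is trivial.

Let $\chi$ be given by Lemma 3.2, and set $\psi=\varphi'\chi$. This map preserves each $D_i$, has class $\beta$, and satisfies
$$d(\varphi,\psi)\le2a+C_g\lambda\le2a+C_g/m.$$
For large $m$ we have $r\lambda<\varepsilon$, so $\psi\in\mathcal M_\varepsilon$ by Theorem 4.1. Since $a$ and $1/m$ can be taken arbitrarily small, $\mathcal M_\varepsilon$ is dense. ∎

### 4.3. Proof of Theorem A

Let $K'$ be a parallel copy of $K$ disjoint from $K$. Choose $\varepsilon$ so that both circles are $\varepsilon$-large, and take $\psi\in\mathcal M_\varepsilon$. Any Hamiltonian diffeomorphism that carries $\psi^n(K)$ to $K$ disjoins $\psi^n(K)$ from $K'$. Hence
$$d(\psi^n(K),K)\ge e(\psi^n(K),K'),$$
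and the right-hand side grows at least linearly in $n$. ∎

### 4.4. Proof of Corollary C

For (1), choose discs of area $\varepsilon$ in $U$ and in $V$. Their boundaries $K$ and $K'$ are $\varepsilon$-large because $\varepsilon<\frac12$. For large $n$ we have $e(\psi^n(K),K')>0$, so $\psi^n(K)$ meets $K'$. Exchanging $U$ and $V$ gives the statement for negative $n$.

For (2), suppose that $\psi^j(K)=K$ with $j\ge1$ and $K$ an $\varepsilon$-large circle. Since $\varepsilon<\frac12$, pushing $K$ slightly to one of its sides gives a disjoint $\varepsilon$-large circle $K'$. Then $e(\psi^{jn}(K),K')=0$ for all $n$, which contradicts $v_\varepsilon(\psi)>0$. ∎
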